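\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{notation}[definition]{Notation}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\newcommand{\fpr}{\operatorname{fpr}}
\newcommand{\dv}[1]{\overrightarrow{#1}}

\begin{document}
\title{Distance-regular graphs with an automorphism fixing a positive proportion of the vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $\Gamma$ be a distance-regular graph with diameter $D\geqslant3$.
The fixed point ratio of $\Gamma$ is the largest proportion of its vertices fixed by a non-identity automorphism.
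Let $\delta>0$ be arbitrary.
We show that if this ratio is at least $\delta$ and $D$ is large in terms of $\delta$, then $\Gamma$ is
(i) a Hamming graph, a Doob graph or a folded cube,
(ii) a Johnson graph or a folded Johnson graph,
(iii) a halved cube or a folded halved cube, or
(iv) an Odd graph or a doubled Odd graph.
Without the condition on $D$, all but finitely many of the further graphs are geometric with bounded smallest eigenvalue, or imprimitive with $D\leqslant4$.
As an application we find the exact threshold in Babai's motion problem: with finitely many exceptions, the ratio exceeds $1/2$ only for Johnson, Hamming and Taylor graphs.
The classification of finite simple groups is not used.
\end{abstract}

\section{Introduction}
In this paper, we ask which distance-regular graphs have a non-identity automorphism that fixes a positive proportion of the vertices.
We start with terminology and earlier work; our general references are \cite{BCN,DKT}.

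\smallskip
Graphs are finite, undirected and simple.
Let $\Gamma$ be a connected graph with distance function $d$.
We write $x\sim y$ for adjacency, $\Gamma_i(x)$ for the set of vertices at distance $i$ from $x$, and $\Gamma(x)=\Gamma_1(x)$.
The \emph{local graph} $\Delta(x)$ is the graph induced on $\Gamma(x)$.
When $d(x,y)=2$, the \emph{$\mu$-graph} $\mu(x,y)$ is the graph induced on $\Gamma(x)\cap\Gamma(y)$.
A \emph{quadrangle} is an induced $4$-cycle.
The graph is \emph{distance-regular} if there are numbers $c_i,a_i,b_i$ such that, whenever $d(x,y)=i$, the vertex $y$ has $c_i$, $a_i$ and $b_i$ neighbors at distance $i-1$, $i$ and $i+1$ from $x$.

\begin{notation}
From now on $\Gamma$ is a distance-regular graph with $n$ vertices, diameter $D\geqslant 3$, valency $k$ and distinct eigenvalues $k=\theta_0>\theta_1>\cdots>\theta_D$. We put
\[
 b=\frac{b_1}{\theta_1+1},\qquad \sigma=k-\theta_1,\qquad M=\max\{a_1,c_2\}.
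\]
The \emph{fixed point ratio} $\fpr(\Gamma)$ is the largest proportion of vertices fixed by a non-identity automorphism of $\Gamma$ (zero if there is none).
\end{notation}

A clique has at most $1-k/\theta_D$ vertices by the Delsarte bound, and $\Gamma$ is \emph{geometric} if its edges are partitioned by cliques of this size, called \emph{lines}.
A \emph{Doob graph} is a Cartesian product of Shrikhande graphs and copies of $K_4$.
The \emph{doubled Odd graph} is the inclusion graph on the $(k-1)$-subsets and $k$-subsets of a $(2k-1)$-set.
A \emph{folded} graph is an antipodal quotient; the \emph{Odd graph} is the folded doubled Odd graph.
A \emph{Taylor graph} has intersection array $\{k,c_2,1;1,c_2,k\}$.

\smallskip
For primitive permutation groups, large fixed point ratios are well understood through the classification of finite simple groups.
Liebeck and Saxl \cite{LS} described the groups with a non-identity element fixing more than $2/3$ of the points, and Guralnick and Magaard \cite{GM} lowered $2/3$ to $1/2$.
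For classical groups acting on subspaces, Frohardt and Magaard \cite{FM} showed that the ratios decay with the dimension of the subspaces.
Babai initiated the search for combinatorial analogues, in which no transitivity is assumed.
He proved that a large primitive strongly regular graph has ratio at most $7/8$, unless it or its complement is a Johnson or Hamming graph \cite{Babai}.
He conjectured that $\fpr(\Gamma)\leqslant1-\gamma$, for an absolute constant $\gamma>0$, if $\Gamma$ is primitive and not a Johnson or Hamming graph.
Kivva \cite{Kivva} proved this with $\gamma$ depending on $D$, and Pyber and Skresanov \cite{PS} obtained $\gamma=C/D^6$.

These results, and the conjecture itself, concern only ratios close to $1$.
We treat every positive ratio. Our main result is the following.

\begin{theorem}\label{thm:main}
For every $\delta>0$ there is an integer $N$ with the following property.
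If $\Gamma$ is a distance-regular graph with $D\geqslant3$, $n>N$ and $\fpr(\Gamma)\geqslant\delta$, then one of the following holds:
\begin{enumerate}[\normalfont(i)]
\item $\Gamma$ is a Hamming graph, a Doob graph or a folded cube.
\item $\Gamma$ is a Johnson graph or a folded Johnson graph.
\item $\Gamma$ is a halved cube or a folded halved cube.
\item $\Gamma$ is an Odd graph or a doubled Odd graph.
\item $\Gamma$ is geometric with $c_2\geqslant2$ and $\theta_D\geqslant-N$.
\item $D=3$ and $\Gamma$ is imprimitive, or $D=4$ and $\Gamma$ is antipodal and bipartite.
\end{enumerate}
\end{theorem}

The diameter is bounded in cases (v) and (vi), so the answer for large diameter is complete.

\begin{corollary}\label{cor:large}
Outside the nine families in Theorem~\ref{thm:main}\,{\rm(i)--(iv)}, the fixed point ratio of a distance-regular graph tends to $0$ as its diameter tends to infinity.
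\end{corollary}

We also obtain the analogue of the Guralnick--Magaard theorem, for all $D\geqslant3$.

\begin{theorem}\label{thm:half}
With finitely many exceptions, a distance-regular graph with $D\geqslant3$ and $\fpr(\Gamma)>1/2$ is a Johnson graph, a Hamming graph or a Taylor graph.
\end{theorem}

Taylor graphs are imprimitive, so Babai's conjecture is a consequence.
The constant $1/2$ is best possible, even for primitive graphs.

\begin{remark}
(i) None of the nine families can be dropped.
Each contains graphs of unbounded diameter in which a transposition of two points, symbols or coordinates fixes $(1/2-o(1))n$ vertices or more.

(ii) Cases (v) and (vi) occur.
A transvection fixes about $q^{-D}n$ vertices of the Grassmann graph $J_q(v,D)$ for large $v$, and about $n/q$ vertices of the point-hyperplane incidence graph of $PG(v,q)$.
We do not list the graphs in these two cases, and we do not compute $N$.
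The graphs in (v) are the subject of a conjecture of Koolen and Bang \cite[Conjecture 7.4]{KB}; see \cite{LK}.
\end{remark}

Our method comes from the work of Koolen, Abdullah, Gebremichel and Lee \cite{KAGL} on $1$-homogeneous graphs.
They let the parameter $b$ control both the smallest local eigenvalue and the cocliques of the $\mu$-graphs.
For large valency a classification theorem then leaves only a few types of local graph, and $\Gamma$ is recognized from these.
We replace their homogeneity hypothesis by an automorphism.
Its fixed vertices force $b$ to be close to $1$, unless $c_2=1$ or we are in case (v) or (vi).
The graphs with $b=1$ and $c_2\geqslant2$ are known from their root representations \cite[Theorem 4.4.11]{BCN}, and Kivva \cite{Kivva} treated $b$ close to $1$ for certain geometric graphs.
We use an approximate root representation, which also captures the folded graphs and the case $c_2=1$.

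\smallskip
The sections are arranged in the following way.
Section~\ref{sec:fix} relates fixed vertices to $\theta_1$.
Sections~\ref{sec:three} and~\ref{sec:two} treat $b$ close to $1$, for $c_2\geqslant3$ and $c_2=2$ respectively.
Section~\ref{sec:one} treats $c_2=1$.
We prove Theorem~\ref{thm:main} and Corollary~\ref{cor:large} in Section~\ref{sec:main}, and Theorem~\ref{thm:half} in Section~\ref{sec:half}.

\section{Fixed vertices and the parameter $b$}\label{sec:fix}
In this section, we set up the Euclidean representation for $\theta_1$ and collect the facts needed later.

Let $u_0=1,u_1,\dots,u_D$ be the standard sequence of $\theta_1$, and put $k_i=|\Gamma_i(x)|$.
The sequence has one sign change \cite[Section 4.1]{BCN}, and $\sum_i k_iu_i=0$.
Since $k_ib_i(u_i-u_{i+1})=\sigma\sum_{l\leqslant i}k_lu_l$, it is strictly decreasing, with $u_D<0$. Put
\[
 \rho_i=\frac{k(1-u_i)}{\sigma},\qquad w_i=\rho_{i+1}-\rho_i>0,\qquad \rho(x,y)=\rho_{d(x,y)}.
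\]
By \cite[Proposition 4.4.1]{BCN} there are vectors $\hat x$, all of squared length $k/(2\sigma)$, with $\|\hat x-\hat y\|^2=\rho(x,y)$.
We write $\dv{xy}=\hat y-\hat x$, and call this a \emph{direction at $x$} if $y\sim x$.
We have $\rho_1=1$, so $\rho_i\leqslant i^2$, and $u_D<0$ gives
\begin{equation}\label{eq:gap}
 \sigma>k/D^2.
\end{equation}
The recurrence for the standard sequence reads
\begin{equation}\label{eq:rec}
 b_iw_i-c_iw_{i-1}=ku_i=k-\sigma\rho_i\qquad(0\leqslant i\leqslant D),
\end{equation}
where $c_0=b_D=0$. In particular, $w_1=1/b$ and $\rho_2=1+1/b$.

A \emph{$j$-rectangle} is a pair of edges $xx'$, $yy'$ with $d(x,y)=d(x',y')=j$ and $d(x,y')=d(x',y)=j+1$.
Thus a $1$-rectangle is a quadrangle. For a $j$-rectangle, expanding the norm gives
\begin{equation}\label{eq:rect}
 \|\dv{xx'}-\dv{yy'}\|^2=2(1-w_j).
\end{equation}

\begin{lemma}[{\cite[Theorem 4.4.3]{BCN}}]\label{lem:local}
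Every local graph of $\Gamma$ has smallest eigenvalue at least $-1-b$.
\end{lemma}

The next lemma follows ideas of Babai \cite{Babai} for (i), and of Pyber and Skresanov \cite{PS} for (ii).

\begin{lemma}\label{lem:fix}
Let $g$ be a non-identity automorphism of $\Gamma$.
Let $F$ and $S$ be its sets of fixed and moved vertices, and let $e$ be the number of edges between them. Then
\begin{enumerate}[\normalfont(i)]
\item $\sigma|S||F|/n\leqslant e\leqslant M|S|$, and hence $\sigma\fpr(\Gamma)\leqslant M$;
\item $e\geqslant k|S||F|/(nD)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The first inequality is the Rayleigh inequality for the characteristic vector of $S$.
A fixed neighbor of $x\in S$ is a common neighbor of $x$ and $gx$, which gives the second.

(ii) Choose a geodesic $x_0,\dots,x_i$ of length $i$ uniformly at random.
By distance-regularity, $(x_0,x_i)$ is a uniform pair at distance $i$, and each $(x_{l-1},x_l)$ is a uniform adjacent pair.
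So $x_0\in S$ and $x_i\in F$ with probability at most $ie/(nk)$.
Averaging over $i$ with weights $k_i/n$ gives $|S||F|/n^2\leqslant De/(nk)$.
\end{proof}

\begin{lemma}[cf.~{\cite[Section 4]{KB}}]\label{lem:geo}
Let $\Gamma$ be geometric with $\theta_D=-m$, and put $s=k/m$.
There are integers $\phi_i$ and $\tau_i$ as follows.
A vertex at distance $i$ from a line has distance $i$ to exactly $\phi_i$ of its vertices.
If $d(x,y)=i$, then exactly $\tau_i$ of the $m$ lines through $y$ have distance $i-1$ from $x$.
We have
\[
 c_{i+1}=\tau_{i+1}\phi_i,\qquad b_i=(m-\tau_i)(s+1-\phi_i)\qquad(0\leqslant i<D),\qquad \tau_D=m.
\]
If $c_2\geqslant2$, then $\phi_1\leqslant\tau_2$ and $D<m^2$.
\end{lemma}

\begin{lemma}[cf.~{\cite[Proposition 9.8]{DKT}}]\label{lem:lines}
Suppose that the edges of $\Gamma$ are partitioned by cliques of size greater than $m$, with exactly $m$ of them through each vertex.
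Then $\Gamma$ is geometric with these cliques as lines, and $\theta_D=-m$.
\end{lemma}
\begin{proof}
Let $A$ be the adjacency matrix and $B$ the vertex-clique incidence matrix.
There are fewer than $n$ cliques, so $BB^{\top}=A+mI$ is singular and $\theta_D=-m$.
The $m$ cliques at a vertex cover its $k$ neighbors, so each attains the Delsarte bound.
\end{proof}

\begin{notation}\label{not:seq}
From here on, $\Gamma$ runs through a sequence of distance-regular graphs with $D\geqslant3$ and $k\to\infty$.
Limits, the symbols $O$ and $o$, and the word \emph{bounded} refer to this sequence.
Assertions about $\Gamma$ are meant for all but finitely many members.
It suffices to prove such an assertion for some subsequence of each subsequence, so we pass to subsequences freely.

We write $\approx$ between numbers or vectors that differ by $o(1)$.
Each use involves boundedly many vertices at bounded distances, and the error is uniform in the choice of these vertices.
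Distinct vertices have $\rho(x,y)\geqslant1$, so $\hat x\approx\hat y$ implies $x=y$.
\end{notation}

\section{Distance-regular graphs with $b$ close to $1$}\label{sec:three}
In this section and the next, we assume that
\begin{equation}\label{eq:hyp}
 c_2\geqslant2,\qquad b\to1,\qquad \sigma=O(M).
\end{equation}
Then $\rho_2\approx2$.
Hence $\rho(x,y)\approx1$ only for adjacent vertices, and the directions from a vertex to two non-adjacent neighbors have inner product $\approx0$.
We first prove three general lemmas, and then settle the case $c_2\geqslant3$.

\begin{lemma}\label{lem:quad}
\begin{enumerate}[\normalfont(i)]
\item If $x,z,y,z'$ is a quadrangle, then $\hat x+\hat y\approx\hat z+\hat z'$, and for each vertex $p$ at bounded distance from $x$,
\[
 \rho(p,x)+\rho(p,y)\approx\rho(p,z)+\rho(p,z').
\]
\item Each vertex of a $\mu$-graph is adjacent to all but at most one of the other vertices of that $\mu$-graph.
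\item If $\Gamma$ has a quadrangle, then $\rho_3\approx3$ and $a_2=2(a_1-c_2+2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Put $v=\hat x+\hat y-\hat z-\hat z'$. Then $v\approx0$ by \eqref{eq:rect}.
The two sides of the displayed relation differ by $\rho_2-2-2\langle\dv{xp},v\rangle$.

(ii) By (i), a non-neighbor $z'$ of $z$ in $\mu(x,y)$ is determined by $x,y,z$.

(iii) Let $p\in\Gamma(x)\setminus\{z,z'\}$ have $\epsilon$ neighbors among $z,z'$.
Then $\rho(p,y)\approx3-\epsilon$ by (i), and so $d(p,y)=3-\epsilon$.
As $b_2>0$, the value $\epsilon=0$ occurs, giving $\rho_3\approx3$.
The value $\epsilon=2$ occurs $c_2-2$ times, and the values of $\epsilon$ add up to $2a_1$.
\end{proof}

\begin{lemma}\label{lem:ext}
Let $x\sim z$, and let $z',w$ be two non-adjacent common neighbors of $x$ and $z$.
Then some $y\in\Gamma_2(x)$ is adjacent to both $z$ and $z'$.
\end{lemma}
\begin{proof}
In the regular graph $\Delta(z)$, the vertices $x$ and $z'$ are adjacent, and $w$ is adjacent to $x$ but not to $z'$.
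So $z'$ has a neighbor $y\neq x$ there that is not adjacent to $x$.
\end{proof}

A \emph{covering} is a graph homomorphism that is bijective on each neighborhood.
If $\Sigma$ covers $\Gamma$, then every eigenvalue of $\Gamma$ is an eigenvalue of $\Sigma$.

\begin{lemma}\label{lem:cover}
Let $\pi:\Sigma\to\Gamma$ be a covering, where $\Sigma$ is a Hamming graph, a Doob graph or a halved cube.
Suppose that $\theta_1(\Gamma)=\theta_j(\Sigma)$ with $j$ bounded, and that $\rho(\pi\xi,\pi\eta)\approx d(\xi,\eta)$ whenever $d(\xi,\eta)$ is bounded.
Then $\Gamma$ is $\Sigma$, a folded cube or a folded halved cube.
\end{lemma}
\begin{proof}
A covering does not increase distances.
Induction on $i$ therefore shows that $\rho_i\approx i$ and that $\pi$ preserves distance $i$, for all $i\leqslant2j$ up to the diameter of $\Sigma$.

Let $(\tilde u_i)$ be the standard sequence of $\Sigma$ for $\theta_j(\Sigma)$, and fix a vertex $\xi$ of $\Sigma$.
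The function $\eta\mapsto u_{d(\pi\xi,\pi\eta)}$ is an eigenfunction for this eigenvalue with value $1$ at $\xi$.
So its average over $\Sigma_i(\xi)$ is $\tilde u_i$.
For $i\leqslant2j$ it is constant on $\Sigma_i(\xi)$. Hence the eigenfunction
\[
 h(\eta)=u_{d(\pi\xi,\pi\eta)}-\tilde u_{d(\xi,\eta)}
\]
vanishes when $d(\xi,\eta)\leqslant2j$.

Every eigenfunction for $\theta_j(\Sigma)$ is a sum of functions that depend on at most $j$ coordinates; in a Doob graph, a Shrikhande factor counts as one coordinate.
If $d(\xi,\eta)>2j$, choose $j+1$ coordinates in which $\eta$ and $\xi$ differ, or $j+1$ disjoint pairs of such coordinates in the halved cube.
Resetting subsets of these to their values in $\xi$ gives $2^{j+1}$ vertices, on which the alternating sum of $h$ is zero.
All of them except $\eta$ are closer to $\xi$. By induction, $h=0$.

Thus $\pi\xi=\pi\eta$ if and only if $\tilde u_{d(\xi,\eta)}=1$, a condition on the distance alone.
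It fails for distances $1$ and $2$.
By \cite[Theorem 4.2.1]{BCN}, either $\pi$ is injective or its fibers are the antipodal classes of $\Sigma$.
In the second case $\Sigma$ is a cube or a halved cube.
\end{proof}

We need the following published results.

\begin{lemma}\label{lem:known}
\begin{enumerate}[\normalfont(i)]
\item {\rm\cite{BN}} No graph has its smallest eigenvalue in the interval $(-2.006,-2)$.
\item {\rm\cite{CGSS}} A connected regular graph with more than $28$ vertices and smallest eigenvalue at least $-2$ is a cocktail party graph, or the line graph of a connected graph that is regular or bipartite semiregular.
\item {\rm\cite{CGTT}} A connected non-bipartite graph with no triangle and no induced $2K_2$ arises from a pentagon by replacing its vertices with cocliques.
\item {\rm\cite[Theorem 9.1.3]{BCN}, \cite[Proposition 4.1]{JK}} Suppose that a connected graph is locally the $(p\times q)$-grid and that its $\mu$-graphs have at most four vertices. If $p\neq q$, it is the Johnson graph $J(p+q,p)$. If it is distance-regular with $c_2=4$, it is a Johnson graph or a folded Johnson graph.
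\item {\rm\cite[Propositions 4.3.6 and 4.3.9]{BCN}} A connected graph that is locally the line graph of $K_\ell$, where $\ell\geqslant5$, is covered by the halved $\ell$-cube.
\end{enumerate}
\end{lemma}

\begin{proposition}\label{prop:three}
Assume \eqref{eq:hyp} and $c_2\geqslant3$.
Then $\Gamma$ is a Johnson graph, a folded Johnson graph, a halved cube or a folded halved cube.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:quad}(ii), two non-adjacent vertices of $\Delta(x)$ have $c_2-2$ or $c_2-1$ common neighbors in $\Delta(x)$.
So $\Delta(x)$ has diameter two, $k\leqslant a_1^2+1$, and $a_1\to\infty$.
It is not a cocktail party graph, since $b_1\geqslant c_2>1$.
By Lemmas~\ref{lem:local} and~\ref{lem:known}(i),(ii), it is the line graph of a connected graph $H_x$, and
\begin{equation}\label{eq:join}
 \text{any two disjoint edges of $H_x$ are joined by $c_2-2$ or $c_2-1$ edges.}
\end{equation}
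In particular, $H_x$ has no induced $2K_2$, and $c_2\leqslant6$.
If $H_x$ is bipartite, then two vertices on the same side have nested, hence equal, neighborhoods.
So $H_x=K_{p,q}$ with $p,q\geqslant2$.
Otherwise $H_x$ is regular with valency $\kappa=a_1/2+1$.

\smallskip
We claim the following for each triangle $\alpha\beta\gamma$ of $H_x$:
\begin{equation}\label{eq:tri}
 \text{some $y\in\Gamma_2(x)$ is adjacent to $\alpha\beta$ and $\alpha\gamma$, and every such $y$ is adjacent to $\beta\gamma$.}
\end{equation}
Existence follows from Lemma~\ref{lem:ext}.
Put $z=\alpha\beta$, $z'=\alpha\gamma$ and $z''=\beta\gamma$.
The common neighbors of $x$ and $z$ form two cliques joined by the edge $z'z''$.
So they induce a connected graph, and $H_z$ is not bipartite; its valency is $\kappa>3$.
The maximal clique $\{x,z',z''\}$ of $\Delta(z)$ is therefore a triangle of $H_z$.
An edge $y$ of $H_z$ that meets $z'$ but not $x$ must meet $z''$. This proves \eqref{eq:tri}.

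\smallskip
First, suppose that $c_2=3$.
Assume that $H_x$ has a triangle $\alpha\beta\gamma$.
By \eqref{eq:join}, no further vertex is adjacent to two of $\alpha,\beta,\gamma$.
Again by \eqref{eq:join}, every edge disjoint from the triangle is opposite to one of its sides in a $4$-cycle of $H_x$.
Such edges exist, and these $4$-cycles are quadrangles of $\Delta(x)$.
Take $y$ as in \eqref{eq:tri}.
The $3(\kappa-2)$ edges that meet the triangle in one vertex have distance $2$ from $y$.
By Lemma~\ref{lem:quad}(i), the edges disjoint from it have distance $3$ from $y$.
So $a_2=3\kappa-6$, whereas Lemma~\ref{lem:quad}(iii) gives $a_2=4\kappa-6$.
Hence no $H_x$ has a triangle.

By Lemma~\ref{lem:known}(iii), or because it is complete bipartite, $H_x$ has two vertices $\beta,\gamma$ with the same neighbors.
Let $\alpha$ be one of these neighbors.
Lemma~\ref{lem:ext} gives $y\in\Gamma_2(x)$ adjacent to $z=\alpha\beta$ and $z'=\alpha\gamma$.
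Let $z''$ be the third vertex of $\mu(x,y)$.
If $z''$ is adjacent to both $z$ and $z'$, then in $H_z$ the disjoint edges $x,y$ are joined by two edges that meet, and $H_z$ has a triangle.
So by Lemma~\ref{lem:quad}(ii) we may assume that $z''=\beta\zeta$ with $\zeta\neq\alpha$.
Now $z'$ and $z''$ have the four common neighbors $x,y,\alpha\beta,\gamma\zeta$.
This contradiction shows that $c_2\neq3$.

\smallskip
Next, suppose that $c_2\geqslant4$ and that $H_x$ is not bipartite.
By \eqref{eq:join}, the complement of $H_x$ has no induced path or cycle on four vertices.
Adjacent vertices of the complement thus have nested, hence equal, closed neighborhoods.
So $H_x$ is regular complete multipartite with at least three parts.
If the parts are not single vertices, then \eqref{eq:join} gives $c_2=4$.
Take $y$ as in \eqref{eq:tri}.
By Lemma~\ref{lem:quad}(ii), the fourth vertex of $\mu(x,y)$ is, say, $\alpha\zeta$.
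Since $\zeta$ is adjacent to $\beta$ or $\gamma$, \eqref{eq:tri} yields a fifth vertex, a contradiction.
So $H_x$ is complete.

\smallskip
By \eqref{eq:join}, either $c_2=4$ and every $H_x$ is complete bipartite, or $c_2\geqslant5$ and every $H_x$ is $K_\ell$, where $\ell=\kappa+1$.
In the first case $k$ and $a_1$ determine the grid, and Lemma~\ref{lem:known}(iv) applies.
In the second case there is a covering $\pi$ from the halved $\ell$-cube $\Sigma$.
The eigenvalues of $\Sigma$ are $k-2j(\ell-j)$ for $0\leqslant j\leqslant\ell/2$, and $\sigma=O(\ell)$.
So $\theta_1(\Gamma)=\theta_j(\Sigma)$ with $j$ bounded.

As $\Sigma$ and $\Gamma$ have the same $a_1$, the map $\pi$ induces isomorphisms of local graphs, and so it sends quadrangles to quadrangles.
Two vertices $\xi,\eta$ of $\Sigma$ at distance $i$ are opposite corners of an induced $i$-cube.
For bounded $i$, Lemma~\ref{lem:quad}(i) writes $\widehat{\pi\eta}-\widehat{\pi\xi}$, up to $o(1)$, as a sum of $i$ unit vectors with inner products $\approx0$.
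Hence $\rho(\pi\xi,\pi\eta)\approx i$, and Lemma~\ref{lem:cover} finishes the proof.
\end{proof}

\section{Distance-regular graphs with $b$ close to $1$ and $c_2=2$}\label{sec:two}
In this section, we assume \eqref{eq:hyp} and $c_2=2$, and we cover $\Gamma$ by a Hamming graph or a Doob graph.
Coverings of this kind go back to \cite[Section 4.3]{BCN} and \cite{Nomura}; we build ours from the representation.

A \emph{component at $x$} is a connected component of $\Delta(x)$.
Call $z,z'\in\Gamma(x)$ \emph{remote} if they are not joined by a path of length at most two in $\Delta(x)$.
Their second common neighbor $y$ then completes a quadrangle, and $\dv{xy}\approx\dv{xz}+\dv{xz'}$.
We call $y$ the \emph{completion} of $z$ and $z'$.

\begin{lemma}\label{lem:bounded}
If some component is not a clique, then $a_1\leqslant48$ and all components have diameter at most $7$.
\end{lemma}
\begin{proof}
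The common neighbors of two adjacent vertices induce a disjoint union of cliques, because $c_2=2$.
There are at most four of these cliques, since Lemma~\ref{lem:local} excludes an induced $K_{1,5}$ in a local graph.
By hypothesis, some edge $xz$ has at least two.
Let $W$ be the largest one, and take $z'$ in another.
By Lemma~\ref{lem:ext} there is a vertex $y$ with $\mu(x,y)=\{z,z'\}$.

We make an observation. Let $\{x_1,x_2\}=\{x,z\}$.
Suppose that, for some of the $w\in W$, we are given a vertex $p_w\in\Gamma_2(x_2)$ adjacent to $w$ and $x_1$.
Then $p_w$ has no other neighbor in $W$, so the $p_w$ are distinct.
They are also pairwise non-adjacent, for $p_w\sim p_{w'}$ would give $p_w$ and $w'$ the three common neighbors $x_1,w,p_{w'}$.

For $w\in W$, let $v_w\neq z$ be the second common neighbor of $w$ and $y$. Then $v_w\in\Gamma_2(x)$.
By the observation, the vertices $v_w$ adjacent to $z$ form a coclique of common neighbors of $z$ and $y$.
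So $v_w\sim z$ for at most four $w$.

For each other $w$, the vertices $z,w,v_w,y$ form a quadrangle.
Let $p_w\neq w$ be the second common neighbor of $x$ and $v_w$. Then $p_w\neq z$, and Lemma~\ref{lem:quad}(i) gives
\[
 \rho(p_w,y)\approx1+\rho(p_w,z)-\rho(p_w,w).
\]
This fails for $p_w=z'$, so $p_w\not\sim y$.
It follows that $p_w\not\sim z$, $p_w\sim w$ and $\rho(p_w,y)\approx2$.
By the observation, the unit vectors $\dv{xp_w}$ have mutual inner products $\approx0$.
Each has inner product $\approx1/2$ with $\dv{xy}$, and $\|\dv{xy}\|^2\approx2$.
By Bessel's inequality there are at most eight of them.
Hence $|W|\leqslant12$ and $a_1\leqslant48$.

\smallskip
Now let $x$ be any vertex, and suppose that $z_0,\dots,z_8$ is a geodesic of $\Delta(x)$.
Write $e_i=\dv{xz_i}$, and let $y$ be the completion of $z_0$ and $z_3$.
Let $t\neq z_0$ be the second common neighbor of $z_1$ and $y$. Then $t\in\Gamma_2(x)$.
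If $t\not\sim z_0$, then $\dv{xt}\approx e_1+e_3$, and $t$ is adjacent to $z_1,z_2,z_3$, which is impossible.
So $\mu(x,t)=\{z_0,z_1\}$ and $d(t,z_2)=d(t,z_3)=2$.

Suppose that $d(t,z_i)=2$ for some $i\geqslant4$.
Let $p_0$ and $p_1$ be the completions of $z_i$ with $z_0$ and $z_1$.
Computing norms gives $p_0\sim t$, $p_0\sim p_1$ and $\rho(p_0,z_1)\approx2$.
Then $p_0$ and $z_1$ have the three common neighbors $z_0,p_1,t$.
Hence $d(t,z_i)=3$ for $i\geqslant4$.

Put $v=e_0+e_1-\dv{xt}$. Using $\rho_3\approx3$, we find that $\|v\|^2\approx1$ and
\[
 \bigl(2\langle v,e_i\rangle\bigr)_{i=0}^{8}\approx(1,1,0,-1,0,0,0,0,0).
\]
The vector $v'=7e_0-4e_1+11e_2-18e_3+15e_4-12e_5+9e_6-6e_7+3e_8$ has $\|v'\|^2\approx105$ and $\langle v,v'\rangle\approx21/2$.
Since $(21/2)^2>105$, this contradicts the Cauchy--Schwarz inequality.
\end{proof}

Let $x\sim z$. Let $C$ be the component at $x$ containing $z$, and $C'$ the component at $z$ containing $x$.
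Send each $p\in\Gamma(x)\setminus C$ to the completion $p'$ of $p$ and $z$, so that $\dv{zp'}\approx\dv{xp}$.
This map is injective and preserves adjacency and non-adjacency.
As local graphs are $a_1$-regular, it sends each component other than $C$ onto a component other than $C'$.
By symmetry, it is a bijection from $\Gamma(x)\setminus C$ to $\Gamma(z)\setminus C'$.
We call it \emph{transport} along $xz$. Note that $|C|=|C'|$.

A \emph{flag} is a vertex together with a component at it.
In the situation above, we say that the flags $(x,C)$ and $(z,C')$ are \emph{linked}.
A \emph{block} is the subgraph induced on the vertices of a class of flags connected by links.

\begin{lemma}\label{lem:block}
Every block is a complete graph $K_{a_1+2}$ or a Shrikhande graph.
It is geodetically closed, and its local graph at each of its vertices is a single component.
\end{lemma}
\begin{proof}
This is clear if all components are cliques.
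Otherwise, by Lemma~\ref{lem:bounded}, the components have bounded size and their number at a vertex tends to infinity.

Fix $i$, and choose $z_1,\dots,z_i$ in distinct components at $x$.
Repeated transport gives a walk of length $i$ from $x$ to a vertex $y$ with $\dv{xy}\approx\sum_l\dv{xz_l}$.
By induction on $i$, we have $d(x,y)=i$ and $\rho_i\approx i$.
For $p\in\Gamma(x)$, the value of $\rho(p,y)$ is $\approx i-1$ if $p$ is some $z_l$, it is $\approx i$ if $p$ is adjacent to some $z_l$, and it is $\approx i+1$ otherwise.
Hence
\begin{equation}\label{eq:ham}
 c_i=i,\qquad a_i=ia_1\qquad\text{for bounded } i.
\end{equation}

Let $(x,C)$ and $(y,C')$ be joined by a chain of links of bounded length.
Transport along the chain matches the directions at $x$ outside $C$ with those at $y$ outside $C'$.
These directions have inner product $\approx0$ with every step of the chain, and hence with $\dv{xy}$.
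If $y=x$, it follows that $C'=C$.
If $d(x,y)=i>0$, it follows that every neighbor of $y$ outside $C'$ has distance $i+1$ from $x$.
So $C'$ contains the $c_i+a_i$ other neighbors of $y$, and $i\leqslant|C'|=|C|$ by \eqref{eq:ham}.
Applying this repeatedly, we see that every geodesic from $y$ to $x$ underlies a chain from $(y,C')$ to $(x,C)$.

By induction on the length of a chain, any two flags of a class are therefore joined by a chain of length at most $|C|$, and the preceding paragraph applies to all of them.
So a block is geodetically closed, and each of its local graphs is one component.
By \eqref{eq:ham}, it is distance-regular with the intersection array of a Hamming graph.
By Egawa's theorem \cite{Egawa}, it is a Hamming graph or a Doob graph.
Being locally connected, it has just one factor.
\end{proof}

\begin{proposition}\label{prop:two}
Assume \eqref{eq:hyp} and $c_2=2$. Then $\Gamma$ is a Hamming graph, a Doob graph or a folded cube.
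\end{proposition}
\begin{proof}
Let $P$ be a block through $x$, and let $p\notin P$ be a neighbor of $x$.
The diameter of $P$ is at most two, so transport gives each $y\in P$ a neighbor $y'$ with $\dv{yy'}\approx\dv{xp}$.
The map $y\mapsto y'$ carries components onto components.
It is therefore an isomorphism from $P$ onto a block through $p$, which we call the \emph{translate} of $P$.
The blocks through $p$ are the block containing $xp$ and the translates of the other blocks through $x$.

Let $\Sigma$ be the Cartesian product of the blocks through one vertex.
A \emph{fiber} of $\Sigma$ is a subgraph obtained by varying one coordinate.
A \emph{frame} at $\xi\in\Sigma$ is a map that sends $\xi$ to a vertex $x$ of $\Gamma$, and the fibers through $\xi$ isomorphically onto the distinct blocks through $x$.
A frame at $\xi$ induces a frame at each neighbor $\xi'$: keep it on the fiber containing $\xi\xi'$, and translate it on the other fibers.

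The fundamental group of $\Sigma$ is generated by conjugates of two kinds of closed walks: those of length at most five in a fiber, and quadrangles that involve two coordinates.
Moving a frame around such a walk changes the position of each image vertex by $o(1)$, and so does not change the frame.
Hence one frame determines a frame at every vertex of $\Sigma$, and these define a covering $\pi:\Sigma\to\Gamma$.

Let $d(\xi,\eta)$ be bounded.
By construction, $\widehat{\pi\eta}-\widehat{\pi\xi}$ is, up to $o(1)$, the sum of the displacements in the separate coordinates.
These have mutual inner products $\approx0$, so $\rho(\pi\xi,\pi\eta)\approx d(\xi,\eta)$.
The graph $\Sigma$ is a Hamming graph or a Doob graph, with eigenvalues $k-j(a_1+2)$, and $\sigma=O(a_1+2)$.
Now apply Lemma~\ref{lem:cover}.
\end{proof}

\section{Distance-regular graphs with $c_2=1$}\label{sec:one}
In this section, we assume that $c_2=1$ and $\fpr(\Gamma)\geqslant\delta$ for a fixed $\delta>0$.
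We take a non-identity automorphism $g$ with $|F|\geqslant\delta n$, in the notation of Lemma~\ref{lem:fix}.
Each edge lies in a unique maximal clique, which we call a \emph{line}, and each $4$-cycle lies in a line.
A line has $s+1=a_1+2$ vertices and a vertex lies on $t+1\geqslant2$ lines.
Thus $k=s(t+1)$ and $b_1=st\geqslant k/2$.

\begin{lemma}\label{lem:one}
We have $\sigma\leqslant3/\delta$ and $D\to\infty$. Moreover, $k-b_i=O(s)$ for each fixed $i$.
\end{lemma}
\begin{proof}
Let $T$ be the set of $x\in S$ that are adjacent to $gx$ and have a fixed neighbor.
For $x\in T$, all fixed neighbors of $x$ lie on the line $L_x$ through $x$ and $gx$, and $L_x$ is $g$-invariant.
The other $t$ lines through $x$ lie in $S$.
None of them contains a second vertex $x'\in T$, since $x,x',gx',gx$ would be a $4$-cycle not contained in a line.
Counting incidences gives $t(s+1)|T|\leqslant(t+1)|S|$.
A vertex of $S\setminus T$ has at most one fixed neighbor, so $e\leqslant(s-1)|T|+|S|\leqslant3|S|$.
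Lemma~\ref{lem:fix}(i) gives $\sigma\leqslant3/\delta$, and \eqref{eq:gap} gives $D\to\infty$.

Let $d(x,y)=i$, and let $U$ be the set of the $k-b_i$ neighbors $z$ of $x$ with $d(z,y)\leqslant i$.
The vector $v=\sum_{z\in U}\dv{xz}$ satisfies $\langle v,\dv{xy}\rangle\geqslant|U|/2$.
Two directions at $x$ have inner product $1/2$ if they lie on one line, and $(1-w_1)/2=(\sigma-s-1)/(2b_1)\leqslant\sigma/k$ otherwise.
So $\|v\|^2\leqslant(s+\sigma)|U|$, and the Cauchy--Schwarz inequality gives $|U|\leqslant4i^2(s+\sigma)$.
\end{proof}

Put $r=\max\{i:(c_i,b_i)=(c_1,b_1)\}$.

\begin{lemma}[Hiraki and Koolen \cite{HK}]\label{lem:HK}
A distance-regular graph with $k\geqslant3$ satisfies $D<k^3r/2$.
\end{lemma}

\begin{lemma}\label{lem:head}
We have $r\leqslant9$ and $|S|=O(k^2e)$.
\end{lemma}
\begin{proof}
Lemmas~\ref{lem:fix}(ii) and~\ref{lem:HK} give $|S|\leqslant k^2re/\delta$, so it suffices to bound $r$.
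Suppose that $l=\lfloor r/2\rfloor\geqslant5$.
Call a walk \emph{reduced} if consecutive edges lie on different lines.
A reduced walk of length at most $r$ is the unique geodesic between its ends.
If both ends are fixed, then all its vertices are fixed.

There are $eb_1^{l-1}$ reduced walks $x_0,\dots,x_l$ with $x_0\in F$ and $x_1\in S$, and all of them end in $S$.
Let $(x_i)$ and $(x_i')$ be two of them with the same end, and let $i$ be least with $x_i=x_i'$.
If $i\geqslant2$, consider the walk $x_0,\dots,x_i,x_{i-1}',\dots,x_0'$, with $x_i$ deleted if $x_{i-1}\sim x_{i-1}'$.
It is reduced, has length at most $r$, has fixed ends and passes through $x_1$, a contradiction.
So $x_1=x_1'$, and at most $k$ of our walks share an end. Therefore
\[
 (k/2)^{l-1}\leqslant b_1^{l-1}\leqslant k|S|/e\leqslant k^3(2l+1)/\delta .
\]
For large $k$, this fails for every $l\geqslant5$.
\end{proof}

\begin{proposition}\label{prop:rect}
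The graph $\Gamma$ contains a $j$-rectangle for some $j\leqslant14$.
\end{proposition}
\begin{proof}
First, suppose that $s>t$. Then $\Gamma$ is geometric by Lemma~\ref{lem:lines}, and we use Lemma~\ref{lem:geo}.
Let $j$ be largest with $c_j=1$. Since $c_D\geqslant t+1$, we have $2\leqslant j<D$.
Moreover, $\tau_i=\phi_{i-1}=1$ for $1\leqslant i\leqslant j$.
So $b_{j-1}=b_1$ and $j\leqslant r+1\leqslant10$.

We show that $\tau_{j+1}\geqslant2$.
Take geodesics $x,x_1,\dots,x_j,y$ and $x,x_1',\dots,x_j',y$ with $x_j\neq x_j'$.
As $c_j=1$, we have $d(x_1,x_j')\geqslant j$, and in particular $x_1\neq x_1'$.
If $\tau_{j+1}=1$, then $x_1\sim x_1'$ and $x_j\sim x_j'$.
Then $d(x_1,x_j')=j$, and the two neighbors $x_j$ and $x_{j-1}'$ of $x_j'$ have distance $j-1$ from $x_1$.
This contradicts $c_j=1$.

Now let $d(x,y)=j$, and let $x'\sim x$ with $d(x',y)=j+1$.
Since $\tau_{j+1}>\tau_j$, some line through $y$ has distance $j$ from both $x$ and $x'$.
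It has $\phi_j$ vertices at distance $j$ from each of them, and $y$ is counted for $x$ but not for $x'$.
So some $y'$ on it is counted for $x'$ but not for $x$. The edges $xx'$, $yy'$ form a $j$-rectangle.

\smallskip
Next, suppose that $s\leqslant t$ and that there is no $j$-rectangle with $j\leqslant14$.
Then $k-b_{16}=O(\sqrt k)$ by Lemma~\ref{lem:one}.
Call $d(x,gx)$ the \emph{displacement} of $x$, and let $A_j$ be the number of vertices with displacement between $1$ and $j$.

Let $x$ have displacement $i$, where $1\leqslant i\leqslant14$.
At least $2b_i-k\geqslant k/2$ neighbors $x'$ of $x$ satisfy $d(x',gx)=d(x,gx')=i+1$.
As there is no $i$-rectangle, they have displacement $i+1$ or $i+2$.
Conversely, let $x'$ have displacement $i'\leqslant16$.
A neighbor of $x'$ with smaller displacement is within distance $i'$ of $gx'$, so there are at most $k-b_{16}$ such neighbors.

Counting edges gives $A_j=O(k^{-1/2}A_{j+2})$ for $j\leqslant14$.
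Hence $e\leqslant kA_2=O(k^{-5/2}|S|)$, which contradicts Lemma~\ref{lem:head}.
\end{proof}

\begin{proposition}\label{prop:one}
The graph $\Gamma$ is an Odd graph or a doubled Odd graph.
\end{proposition}
\begin{proof}
Take a $j$-rectangle $xx'$, $yy'$ with $j\leqslant14$.
Then $w_j\leqslant1$ by \eqref{eq:rect}, so \eqref{eq:rec} gives $b_j\geqslant k-\sigma j^2$.
Thus $s=k-b_1$ is bounded.
By Lemma~\ref{lem:one}, $a_i$ and $c_i$ are bounded for each fixed $i$.
Now \eqref{eq:rec} gives $w_i\approx1$ and $\rho_i\approx i$.
Also $c_{j+1}>c_j$, because $y'$ lies in $\Gamma(y)\cap\Gamma_j(x')$ but not in its subset $\Gamma(y)\cap\Gamma_{j-1}(x)$.

\smallskip
We first show that $a_1=a_2=0$ and $c_3=2$.
Call $i$ \emph{good} if, whenever $d(x,y)=i$, all but boundedly many directions at $x$ are $\approx$ to directions at $y$.

The number $j$ is good.
Indeed, let $d(x,y)=j$, $x'\sim x$ and $d(x',y)=j+1$.
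As $c_{j+1}>c_j$, there is $y'\sim y$ with $d(x',y')=j$ and $d(x,y')\geqslant j$.
If $d(x,y')=j+1$, then $\dv{xx'}\approx\dv{yy'}$ by \eqref{eq:rect}.
The case $d(x,y')=j$ arises for at most $a_j^2$ vertices $x'$.
So there are at most $k-b_j+a_j^2$ exceptions.

Since $b_{j-1}>s$, some two vertices at distance $2$, and hence any two, have a common vertex at distance $j$.
So $2$ is good.
If $a_2>0$, then in the same way $1$ is good.
In that case, for $x\sim y$ there are $x'\in\Gamma(x)\cap\Gamma_2(y)$ and $y'\sim y$ with $\dv{xx'}\approx\dv{yy'}$.
Then $\rho(x',y')\approx1$ and $\rho(x,y')\approx2$, so $x$ and $y'$ are two common neighbors of $x'$ and $y$, a contradiction.
Hence $a_2=0$, and so $a_1=0$.

Let $d(x,y)=2$, with common neighbor $z$.
For each $x'\in\Gamma(x)\setminus\{z\}$ there are $c_3-1$ vertices $y'\in\Gamma(y)\setminus\{z\}$ with $d(x',y')=2$.
Each gives a $2$-rectangle, so $\dv{xx'}\approx\dv{yy'}$ and there is at most one.
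As $2$ is good, $c_3=2$. We have shown that
\begin{equation}\label{eq:match}
 \text{$\approx$ matches the directions at $x$ other than $\dv{xz}$ with those at $y$ other than $\dv{yz}$,}
\end{equation}
and that $x',y'$ are matched exactly when $d(x',y')=2$.

\smallskip
Next, let $K$ be a component of the distance-$2$ graph of $\Gamma$.
A neighbor $y$ of $x$ in $K$ is given by a path $x,z,y$ of $\Gamma$.
By \eqref{eq:match}, applied to pairs of neighbors of $x$, two such vertices $y,y'$ are adjacent in $K$ exactly when $z=z'$ or $\dv{zy}\approx\dv{z'y'}$.
So $K$ is locally the $(k\times(k-1))$-grid.

Let $x_0,\dots,x_4$ be a walk of $\Gamma$ whose ends have distance $2$ in $K$, and put $e_i=\dv{x_{i-1}x_i}$.
Non-backtracking walks of length three are geodesics, so their three steps have inner products $\approx0$.
By \eqref{eq:match}, $e_4$ is $\approx$ to a direction at $x_1$.
This direction is not $-e_1$, for otherwise $\rho(x_0,x_4)\approx2$.
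Hence $\rho(x_0,x_4)\approx4$ and $d(x_0,x_4)=4$.
A direction at $x_0$ other than $e_1$ is $\approx$ to a direction at $x_2$.
Unless the latter is $e_3$, it has inner product $\approx0$ with each of $e_1,\dots,e_4$, and so leads away from $x_4$.
Thus $c_4\leqslant2$, and $x_0,x_4$ have at most $c_4c_3\leqslant4$ common neighbors in $K$.
By Lemma~\ref{lem:known}(iv), $K=J(2k-1,k-1)$.

\smallskip
Finally, the description of the grid shows that the neighborhoods $\Gamma(z)$ contained in $K$ are exactly the maximal cliques of size $k$ of $K$.
These correspond to the $k$-subsets of the $(2k-1)$-set.
If $\Gamma$ is bipartite, it is therefore the doubled Odd graph.

Otherwise $K$ contains all vertices.
Send each vertex to the complement of the $k$-set given by its neighborhood.
This is an automorphism of $K$, so it is induced by a permutation $\omega$ of the $2k-1$ points.
Thus $X\sim Y$ in $\Gamma$ if and only if $X\cap\omega Y=\varnothing$, and symmetry gives $\omega^2=1$.
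A shortest closed walk of odd length through $X$ has length $2|X\cap\omega X|+1$.
By distance-regularity, this does not depend on $X$.
As $\omega$ has a fixed point, some $(k-1)$-set is $\omega$-invariant.
Hence all of them are, $\omega=1$, and $\Gamma$ is the Odd graph.
\end{proof}

\section{Distance-regular graphs with large fixed point ratio}\label{sec:main}
In this section, we deal with graphs in which $a_1$ or $c_2$ is proportional to $k$, and then prove the main theorem.

\begin{lemma}\label{lem:finite}
\begin{enumerate}[\normalfont(i)]
\item {\rm\cite{BDKM}} There are only finitely many distance-regular graphs of each valency $k\geqslant3$.
\item {\rm\cite{KP13}} Let $\varepsilon>0$. All but finitely many distance-regular graphs with $k\geqslant3$, $D\geqslant3$ and $c_2\geqslant\varepsilon k$ satisfy Theorem~\ref{thm:main}\,{\rm(vi)}.
\end{enumerate}
\end{lemma}

The next lemma is a version of Bose's clique argument; cf.~\cite[Section 9]{DKT}.

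\begin{lemma}\label{lem:bose}
If $c_2=o(k)$ and $k=O(a_1)$, then $\Gamma$ is geometric and $\theta_D$ is bounded.
\end{lemma}
\begin{proof}
A coclique of size $l$ in a local graph gives $k\geqslant la_1-\binom l2c_2$, so such cocliques have bounded size.
If $y_1,\dots,y_m$ is a maximal coclique of $\Delta(x)$, then $ma_1-o(k)\leqslant k\leqslant m(a_1+1)$.
So $m\approx k/a_1$, and all maximal cocliques of all local graphs have the same size $m$.
The vertices of $\Delta(x)$ that are neither equal nor adjacent to any of $y_2,\dots,y_m$ therefore form a clique.
It contains $y_1$ and has size $a_1+o(k)$.

Thus every edge lies in a maximal clique of size $a_1+o(k)$.
Two maximal cliques share at most $c_2$ vertices, so an edge lies in only one maximal clique of size greater than $2a_1/3$.
Each vertex lies in exactly $m$ of these cliques, and Lemma~\ref{lem:lines} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
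Suppose that the theorem fails for some $\delta$, and choose a counterexample for each $N=1,2,\dots$.
A polygon has fixed point ratio at most $2/n$.
So $k\to\infty$ by Lemma~\ref{lem:finite}(i), and we are in the setting of Notation~\ref{not:seq}.

If $c_2=1$, then Proposition~\ref{prop:one} gives (iv). So let $c_2\geqslant2$.
If $c_2/k$ is bounded away from zero, then Lemma~\ref{lem:finite}(ii) gives (vi).
If $c_2=o(k)$ and $a_1/k$ is bounded away from zero, then Lemma~\ref{lem:bose} gives (v) for large $N$.
In the remaining case $M=o(k)$. By Lemma~\ref{lem:fix}(i) we have $\sigma\leqslant M/\delta$, and hence
\[
 b=\frac{k-a_1-1}{k-\sigma+1}\to1 .
\]
So \eqref{eq:hyp} holds, and Propositions~\ref{prop:three} and~\ref{prop:two} give (i), (ii) or (iii).
Every case contradicts the choice of the sequence.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:large}]
Let $\delta>0$, and take $N$ from Theorem~\ref{thm:main}.
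If $D>\max\{4,N^2\}$, then $n>N$ and (vi) fails, and (v) fails by Lemma~\ref{lem:geo}.
So $\fpr(\Gamma)<\delta$ outside the nine families.
\end{proof}

\section{Automorphisms fixing more than half of the vertices}\label{sec:half}
In this section, we go through the cases of Theorem~\ref{thm:main} for $\delta=1/2$.
We keep the notation of Lemma~\ref{lem:fix}.

\begin{lemma}\label{lem:nine}
If $\Gamma$ is as in Theorem~\ref{thm:main}\,{\rm(i)--(iv)} and is not a Johnson or Hamming graph, then $\fpr(\Gamma)\leqslant1/2$.
\end{lemma}
\begin{proof}
Recall that $k$ is large.
The pair $(\sigma,M)$ equals $(4,2)$ for Doob graphs and folded cubes, and $(2,1)$ for Odd graphs.
It equals $(4\ell-2,2\ell-2)$ for the folded graph of $J(2\ell,\ell)$, and $(4\ell-8,2\ell-4)$ for the folded halved $\ell$-cube.
In these cases Lemma~\ref{lem:fix}(i) applies.
An automorphism of a doubled Odd graph with a fixed vertex comes from a permutation of the points, and has the same ratio as on the Odd graph.
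The automorphisms of a halved cube are affine maps of the binary even-weight space, and a non-identity affine map fixes at most half of that space.
\end{proof}

\begin{lemma}\label{lem:imp}
If $\Gamma$ is as in Theorem~\ref{thm:main}\,{\rm(vi)} and $\fpr(\Gamma)>1/2$, then $\Gamma$ is a Taylor graph.
\end{lemma}
\begin{proof}
Take $g\neq1$ with $|F|>n/2$. If $\Gamma$ is bipartite, then $g$ preserves both sides.

Let $\Gamma$ be bipartite with $D=3$. It is the incidence graph of a symmetric design on $v$ points.
If $k=v-1$, it is a Taylor graph.
If $k<v-1$, then by Feit \cite{Feit} a non-identity automorphism of the design fixes at most $v/2$ points, and dually at most $v/2$ blocks.

In the other cases $\Gamma$ is antipodal, say with classes of size $p$.
Take $x\in S$ with a fixed neighbor. Then $d(x,gx)\leqslant2$, so $g$ moves the whole antipodal class of $x$.

If $D=3$, then every vertex outside this class has a neighbor in it.
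So $p(k+1)/2<|F|\leqslant pM$.
For $p\geqslant3$ we have $c_2=b_1/(p-1)<k/2$, and hence $a_1>k/2$.
But a distance-regular graph with $D\geqslant3$ and $a_1>k/2$ is a Taylor graph, by \cite[Theorem 16]{KP12}.
So $p=2$, as required.

If $D=4$, then $k=pc_2$ and each side has $pk$ vertices.
Every vertex on the side opposite to $x$ has a neighbor in the class of $x$.
So this side has at most $pc_2\leqslant pk/2$ fixed vertices.
If one of its moved vertices has a fixed neighbor, then the same bound holds for the side of $x$.
If not, then by regularity the side of $x$ has at least as many moved vertices.
Either way $|F|\leqslant n/2$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:geo}
If $\Gamma$ is geometric with $c_2\geqslant2$, $\theta_D$ is bounded and $\fpr(\Gamma)>1/2$, then \eqref{eq:hyp} holds.
\end{proposition}
\begin{proof}
Lemma~\ref{lem:fix}(i) gives $\sigma<2M$, so we must show that $b\to1$.
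By Lemma~\ref{lem:geo}, we may assume that $m$, $D$ and all $\tau_i$ are constant.
Then $s\to\infty$, $c_2\leqslant m^2$ and $M=a_1=s+O(1)$.
We may also assume that each $u_i$ converges.
Let $i<D$ be the largest index for which the limit is positive.
By \eqref{eq:rec}, $b_iw_i\geqslant ku_i$.
As $w_i\leqslant D^2$, both $w_i$ and $b_i/k$ are bounded away from zero.

Take a vertex $y$ at distance $i$ from a line.
The line contains $l=\min\{\phi_i,s+1-\phi_i\}$ disjoint pairs $z,z'$ with $d(y,z)=i$ and $d(y,z')=i+1$.
The vectors $\hat z-\hat z'$ are orthonormal, and each has inner product $w_i/2$ with $\hat y$.
By \eqref{eq:gap}, $\|\hat y\|^2<D^2/2$, so $l$ is bounded.
Since $s+1-\phi_i\geqslant b_i/m\to\infty$, the number $\phi_i$ is bounded.
Hence so are $c_{i+1}$ and $c_i$.

Now \eqref{eq:rec} at $i+1$ gives $ku_{i+1}\geqslant-O(1)$, so $u_{i+1}\to0$.
At $i$ it gives $b_i(u_i-u_{i+1})=\sigma u_i+O(1)$. Therefore
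\[
 \sigma=b_i+o(k)=\nu s+o(s),\qquad\text{where $\nu=m-\tau_i$ is a positive integer.}
\]
Since $\sigma<2M$, we have $\nu\leqslant2$. If $\nu=1$, then $b\to1$.

Suppose that $\nu=2$, and take $g\neq1$ with $|F|>n/2$.
Lemma~\ref{lem:fix}(i) forces $|S|/n\to1/2$ and $e/(sn)\to1/2$.
A line that is not $g$-invariant has at most one fixed vertex, so such lines contribute at most $m|S|$ to $e$.
For an invariant line $L$, put $p_L=|L\cap S|$.
A moved vertex lies on at most one invariant line, so $P=\sum_Lp_L\leqslant n/2$.
There are $mn/(s+1)$ lines in all, and the Cauchy--Schwarz inequality gives
\[
 e-m|S|\leqslant\sum_Lp_L(s+1-p_L)\leqslant(s+1)\Bigl(P-\frac{P^2}{mn}\Bigr)\leqslant(s+1)n\Bigl(\frac12-\frac1{4m}\Bigr).
\]
This contradicts $e/(sn)\to1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:half}]
Suppose that there are infinitely many counterexamples.
As before, they form a sequence with $k\to\infty$. Apply Theorem~\ref{thm:main} with $\delta=1/2$.
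In case (v), Propositions~\ref{prop:geo}, \ref{prop:three} and~\ref{prop:two} lead back to cases (i)--(iii).
Cases (i)--(iv) are excluded by Lemma~\ref{lem:nine}, and case (vi) by Lemma~\ref{lem:imp}.
\end{proof}

We close with a comment on the sharpness of Theorem~\ref{thm:half}.

\begin{remark}
(i) The halved $\ell$-cube is primitive for odd $\ell$, and a transposition of two coordinates fixes exactly half of its vertices.

(ii) Taylor graphs must be excluded, and not only the bipartite ones.
Take an elliptic quadratic form on $\mathbb F_2^{2h}$ with $h\geqslant3$, and join two non-zero singular vectors when they are not orthogonal.
This strongly regular graph is the local graph of a Taylor graph on $2^{2h}-2^h$ vertices.
An orthogonal transvection induces an automorphism fixing $2^{2h-1}$ of them.
For $h=3$ this is the Gosset graph.
\end{remark}

\end{document}
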